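\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\EE}{\mathbb E}
\newcommand{\B}{\mathrm B}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dd}{\operatorname{d}}
\newcommand{\jk}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1 - }}

\begin{document}

\title[Derivation of Lieb's equations for the Bose gas]{Derivation of Lieb's equations for the ground state of the Bose gas: Low Density, High Density and Weak Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1963 Lieb proposed a family of nonlinear equations for the pair correlation function of the ground state of a Bose gas, the wave function itself being regarded as a probability density. They rest on an uncontrolled factorization hypothesis, and no relation between their solutions and the true correlation function has been proved. We prove such a relation, in the thermodynamic limit, in three regimes. At low density, for a fixed repulsive potential, the ``simple equation'' is asymptotically exact on the scale of the potential. At weak coupling it is also exact on the scale of the healing length. At high density, for a class of fixed potentials of positive type that includes the exponential, we show that the ``full'', ``big'' and ``medium'' equations have solutions, which was an open problem, and that these solutions are asymptotically exact. For the medium equation this holds even in relative terms for the structure factor, which tends to zero, and we obtain Bogolyubov's correction to the high density energy as a consequence. We also prove, at every density, a lower bound on the structure factor that is linear in the momentum and uniform in the volume.
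\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the Hamiltonian
\begin{equation}
H=-\frac12\sum_{i=1}^N\Delta_i+\V,\qquad \V=\sum_{i<j}v(x_i-x_j),
\end{equation}
for $N=\rho|\Lambda|$ bosons on a three-dimensional cubic torus $\Lambda$, with a radial potential $v\geqslant0$, periodized. Integrals over particle positions are taken with the normalized measure $dx_i/|\Lambda|$. Let $E$ be the lowest eigenvalue and $\psi>0$ the ground state, normalized by $\int\psi=1$. For a probability density $\nu$ we write $\nu(F)=\int\nu F$. Our subject is the function $u_N$ defined by
\begin{equation}
1-u_N(x_1-x_2)=\int\psi\ \frac{dx_3}{|\Lambda|}\cdots\frac{dx_N}{|\Lambda|}\ .
\end{equation}
It determines the energy, since integrating $H\psi=E\psi$ gives
\begin{equation}\label{sum}
E=\psi(\V)=\frac{N(N-1)}{2|\Lambda|}\int_\Lambda v(1-u_N)\,dx\ .
\end{equation}

Lieb \cite{Li63} assumed that the three- and four-point functions of $\psi$ factorize, and found that in the thermodynamic limit $u_N$ should solve the {\em full equation}
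\begin{equation}\label{full}
-\Delta u=(1-u)(v-2\rho K+\rho^2L),\qquad S=(1-u)v,\quad K=u*S,
\end{equation}
where
$$L=u*u*S-2u*(uK)+\tfrac12L_4,\qquad L_4(x)=\iint u(y)u(z)u(y-x)u(z-x)S(z-y)\,dy\,dz .$$
Dropping $L_4$ gives the {\em big equation}. Further approximations \cite{CHJL21} give the {\em medium equation}
\begin{equation}\label{medium}
-\Delta u=S-2\rho\,u*S+\rho^2u*u*S
\end{equation}
and the {\em simple equation}
\begin{equation}\label{simple}
(-\Delta+4e+v)u=v+2e\rho\,u*u,\qquad 2e=\rho\int(1-u)v\,dx\ .
\end{equation}

Carlen, Jauslin and Lieb \cite{CJL20,CJL21} showed that for every $\rho$, \eqref{simple} has an integrable solution with $0\leqslant u\leqslant1$, and that such solutions satisfy $\rho\int u=1$. By a solution of \eqref{simple} we always mean one of these. They also showed that $u$ decays like $|x|^{-4}$, and that the equation reproduces the Lee--Huang--Yang energy and Bogolyubov's condensate fraction. Bahri and Jauslin \cite{BJ26} recently treated hard cores, and Monte Carlo simulations agree closely with the big equation \cite{CHJL21}. Two basic questions are raised in \cite{CJL21} and left open. Are the solutions of these equations close to $u_N$? Does the full equation have a solution at all? The second is open for the big and medium equations too \cite{Ja23}.

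Much is now known about the many-body problem itself. The low density energy was established in \cite{Dy57,LY98,YY09,FS20}, and a weak coupling version in \cite{GS09}. Proofs of condensation and of Bogolyubov's depletion formula in the dilute gas have been announced in \cite{OAI26}; we do not use them. These results concern expectation values in the ground state, and $u_N$ is not one. It is a ratio of matrix elements between $\psi$ and the constant function, whose overlap is expected to be exponentially small in the volume. Approximating the ground state in energy therefore gives no direct information on $u_N$, apart from the single number \eqref{sum}.

In this paper we answer the first question at low density, at high density and at weak coupling, and the second at high density. In each case we prove a one-sided bound on $u_N$ that is asymptotically sharp. The identity \eqref{sum} and an upper bound on $E$ then show that it is almost saturated.

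Several problems remain. For a fixed potential and $\rho\to0$ we control $u_N$ on the scale of the potential only; to reach the healing length we need weak coupling. At intermediate densities we have only a one-sided bound. We do not prove that $u_N$ converges as $N\to\infty$, so our estimates are stated for the $\limsup$.

\subsection{Main results}
Except in Theorem~\ref{low}, we take $v=\lambda w$ with $0<\lambda\leqslant1$. Here $w\geqslant0$ is a fixed radial function such that, for some $s\geqslant4$ and all multi-indices $\alpha$,
\begin{equation}\label{hyp}
\hat w(k)\geqslant c\jk k^{-s},\qquad|\partial^\alpha\hat w(k)|\leqslant C_\alpha\jk k^{-s-|\alpha|},\qquad\jk k=(1+k^2)^{1/2},
\end{equation}
where $\hat w(k)=\int e^{-ikx}w\,dx$. Such a $w$ is H\"older continuous and decays faster than any power. Every positive multiple of $e^{-|x|}$, the main example of \cite{CHJL21}, satisfies \eqref{hyp} with $s=4$. The constants $c,C,\rho_0$ depend only on $w$, and we set $\sigma=\rho\lambda$.

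For $k\neq0$ in the dual lattice, let $n_k=\sum_je^{-ikx_j}$ and
$$U_N(k)=\frac{N-1}{|\Lambda|}\hat u_N(k),\qquad\Sigma_N(k)=1-U_N(k)=\frac1N\psi(|n_k|^2).$$
Thus $U_N$ corresponds to $\rho\hat u$, and $\Sigma_N$ is the structure factor of $\psi$. We measure errors by
$$\|F\|=\int\frac{dk}{(2\pi)^3}\hat w|F|,\qquad\|F\|_N=\frac1{|\Lambda|}\sum_{k\neq0}\hat w|F|,\qquad\dd(F)=\limsup_{N\to\infty}\|U_N-F\|_N,$$
the limit being taken at fixed $\rho$ and $\lambda$. We have $\V=\V_*+\frac1{2|\Lambda|}\sum_{k\ne0}\hat v|n_k|^2$ with a constant $\V_*$, and $\V_*/N\to\frac\rho2\hat v(0)-\frac12v(0)$. So \eqref{sum} reads
\begin{equation}\label{sum2}
\varepsilon_N:=\frac{E-\V_*}N=\frac\lambda2\|\Sigma_N\|_N\ .
\end{equation}
The constant trial function gives $\varepsilon_N\leqslant C\lambda$. Finally, let
\begin{equation}\label{bog}
\Sigma_\B(k)=\frac2{1+\sqrt{1+4\rho\hat v(k)/k^2}},\qquad U_\B=1-\Sigma_\B,\qquad\varepsilon_\B=\frac\lambda2\|\Sigma_\B\|\ .
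\end{equation}
Then $k^2U_\B=\rho\hat v(1-U_\B)^2$, and $\frac\rho2\hat v(0)-\frac12v(0)+\varepsilon_\B$ is Bogolyubov's energy per particle.

The first theorem needs no small parameter.

\begin{theorem}[Lower bound on the structure factor]\label{lower}
For all $N\geqslant2$, all $\Lambda$ and all $k\neq0$,
\begin{equation}\label{cr}
\frac1{\Sigma_N(k)}\leqslant\frac12+\frac12\sqrt{1+\frac{4\rho\hat v(k)+C\jk k^{s-2}\varepsilon_N}{k^2}}+8\varepsilon_N+C\frac{\log(2+\rho)}\rho\ .
\end{equation}
In particular, at every density, $\Sigma_N(k)\geqslant c_\rho|k|$ for $0<|k|\leqslant1$, with $c_\rho>0$ independent of the volume.
\end{theorem}

\begin{remark}
Suppose that $U_N$ converges locally uniformly to $\rho\hat u$, with $u\in L^1$ and $\rho\int u=1$, as \eqref{simple} predicts. If $\int|x||u|$ were finite, then $1-\rho\hat u(k)=\rho\int(1-\cos kx)u$ would be $o(|k|)$. Hence $u$ cannot be $O(|x|^{-p})$ for any $p>4$.
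\end{remark}

The next two theorems concern high density. They cover a fixed potential ($\lambda=1$), the mean-field scaling $\lambda=1/\rho$, and everything in between. Let $\eta=\rho^{-1/(s+2)}$.

\begin{theorem}[Existence of solutions]\label{exist}
Let $\rho\geqslant\rho_0$ and $\rho^{-1}\leqslant\lambda\leqslant1$. Each of the full, big and medium equations has a continuous radial solution $u\in L^2(\R^3)$ with $|u|<1$ and $|\rho\hat u-U_\B|\leqslant C\eta^2$. For the medium equation, $|\rho\hat u-U_\B|\leqslant C\eta^2\Sigma_\B$.
\end{theorem}

\begin{theorem}[High density]\label{high}
Let $\rho\geqslant\rho_0$ and $\rho^{-1}\leqslant\lambda\leqslant1$. Each of the solutions of Theorem~\ref{exist} satisfies
\begin{equation}\label{high1}
\dd(\rho\hat u)\leqslant C\eta\,\|\rho\hat u\|\ .
\end{equation}
The solution of the medium equation also satisfies
\begin{equation}\label{high2}
\dd(\rho\hat u)\leqslant C\eta\,\|1-\rho\hat u\|\ .
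\end{equation}
Moreover,
\begin{equation}\label{high3}
\lim_{N\to\infty}\frac EN=\frac\rho2\hat v(0)-\frac12v(0)+\varepsilon_\B(1+O(\eta))\ .
\end{equation}
\end{theorem}

For a fixed potential $\|1-\rho\hat u\|\to0$, so \eqref{high2} is much finer than \eqref{high1}. If $s>8$, then $\varepsilon_\B\sim\frac1{2\sqrt\rho}\int\frac{dk}{(2\pi)^3}|k|\sqrt{\hat v}$. The first two terms of \eqref{high3} go back to \cite{Li63}; see also \cite{MP24}. We know of no earlier proof of the third for a fixed potential in the thermodynamic limit.

The simple equation is meant for the case $\sigma\ll1$, in which the healing length $\sigma^{-1/2}$ is much longer than the range of $v$.

\begin{theorem}[Weak coupling]\label{weak}
Let $\rho\geqslant\rho_0$ and $\rho^{-3/2}\leqslant\lambda\leqslant\rho^{-1}$. Every solution of the simple equation satisfies
\begin{equation}
\dd(\rho\hat u)\leqslant C\sigma^{3/2}\big(\sigma^{1/2}+\rho^{-3/20}\big)\ .
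\end{equation}
\end{theorem}

As $\sigma\to0$, the momenta $|k|\leqslant\sqrt\sigma$ contribute an amount of order $\sigma^{3/2}$ to $\|\rho\hat u\|$. This is also the order of the Lee--Huang--Yang term in $\varepsilon_\B/\lambda$. The relative error therefore vanishes on the scale of the healing length, where the nonlinear term of \eqref{simple} is as large as the others.

The last theorem requires neither weak coupling nor positive type.

\begin{theorem}[Low density]\label{low}
Let $v$ be a fixed continuous radial function with $0\leqslant v\leqslant C\jk x^{-8}$, and let $u$ be a solution of the simple equation at density $\rho$. Then
\begin{equation}
\lim_{\rho\to0}\ \limsup_{N\to\infty}\int_\Lambda v\,|u_N-u|\,dx=0\ .
\end{equation}
\end{theorem}

\subsection{Tools for the proofs: a path measure and an urn}
Fix $T>0$. Under $\mathbb P_0$, let $Y=(y_1,\dots,y_N)$ have density $\psi$, and let $B=(B_1,\dots,B_N)$ be independent Brownian motions started at $Y$. By the Feynman--Kac formula,
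\begin{equation}\label{path}
\mathbb P=\exp\Big(TE-\int_0^T\V(B(t))\,dt\Big)\,\mathbb P_0
\end{equation}
is a probability measure, under which $B(T-t)$ has the density
$$\mu_t=\chi_t\psi,\qquad\chi_t=e^{-t(H-E)}1\ .$$
In particular $B(T)$ has density $\psi$. Under \eqref{hyp}, Schauder estimates show that $\mu_t$ is $C^2$ in space and $C^1$ in $t\geqslant0$. It is positive and translation invariant, and
\begin{equation}
\partial_t\mu_t+\nabla\cdot(\mu_tW_t)=0,\qquad W_t=\tfrac12\nabla\log(\psi/\chi_t)\ .
\end{equation}

\begin{lemma}\label{apriori}
For all $T>0$,
\begin{equation}\label{ap}
\frac1N\int_0^T\mu_t(\V-\V_*)\,dt\leqslant T\varepsilon_N,\qquad\frac1N\int_0^\infty\mu_t(|W_t|^2)\,dt\leqslant2\varepsilon_N+C\frac{\log(2+\rho)}\rho\ .
\end{equation}
\end{lemma}

The curve $\mu_t$ minimizes an action of the kind used in stochastic mechanics \cite{Ya81}, and Theorem~\ref{lower} comes from its second variation. This is a space-time counterpart of Mermin's inequality \cite{Me68} and of Puff's third moment sum rule \cite{Pu65}, which apply to classical Gibbs measures and to $\psi^2$ respectively.

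For the upper bound on $E$ we build a trial state by placing the particles one at a time, imitating sampling without replacement in each Fourier mode.

\begin{lemma}\label{urn}
Let $\rho\geqslant\rho_0$ and $\rho^{-3/2}\leqslant\lambda\leqslant1$. Put $\delta=\rho^{-1/5}$ if $\sigma>1$, and $\delta=\rho^{-2/5}$ if $\sigma\leqslant1$. Then
$$\lim_{N\to\infty}\varepsilon_N\leqslant\big(1+C\delta\min\{1,\sigma\}\big)\varepsilon_\B\ .$$
\end{lemma}

We take for granted the standard fact that $E/N$ has a thermodynamic limit \cite{Ru69}. We write $\Ent(\nu)=\int\nu\log\nu$, and recall that the energy of $\sqrt\nu$ is
\begin{equation}\label{gsr}
\mathcal E(\nu):=\nu\big(\tfrac18|\nabla\log\nu|^2+\V\big)=E+\tfrac12\nu\big(|\nabla\log(\sqrt\nu/\psi)|^2\big)
\end{equation}
for every positive Lipschitz density $\nu$, symmetric or not. We also put $k_*=\max\{1,\sigma\}^{1/(s+2)}$. By \eqref{hyp}, if $\sigma\geqslant1$ then
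\begin{equation}\label{kstar}
k^2+\rho\hat v(k)\geqslant ck_*^2,\qquad k_*^3\leqslant\sqrt\sigma\leqslant\sqrt\rho,\qquad\lambda/k_*\leqslant\eta,\qquad\lambda/k_*^2\leqslant\eta^2 .
\end{equation}

\section{Lower bound on the structure factor -- Proof of Theorem~\ref{lower}}\label{sec:lower}

\step1 Let $(\nu_t)_{0\leqslant t\leqslant T}$ be a $C^1$ curve of positive probability densities with $\partial_t\nu+\nabla\cdot(\nu Z)=0$. Define
$$\mathcal A[\nu]=\tfrac12\Ent(\nu_0)+\int_0^T\big(\tfrac12\nu_t(|Z_t|^2)+\mathcal E(\nu_t)-E\big)\,dt\ .$$
Let $\Psi=\psi/\|\psi\|_2$ and $D(\nu)=\frac12\nu(\log(\nu/\Psi^2))\geqslant0$. By \eqref{gsr},
\begin{equation}\label{Ddot}
\frac d{dt}D(\nu_t)=\nu_t\big(Z_t\cdot\nabla\log(\sqrt{\nu_t}/\psi)\big)\geqslant-\tfrac12\nu_t(|Z_t|^2)-\mathcal E(\nu_t)+E\ .
\end{equation}
Equality holds for $(\mu_t,W_t)$, because $W_t=-\nabla\log(\sqrt{\mu_t}/\psi)$. Note also that
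$$\tfrac12\Ent(\nu_0)+D(\nu_0)=\nu_0(\log(\nu_0/\psi))+\log\|\psi\|_2 .$$
Hence, if $\nu_T=\mu_T$, then for every bounded $F$,
\begin{equation}\label{action}
\mathcal A[\nu]-\mathcal A[\mu]\geqslant\nu_0(\log(\nu_0/\psi))\geqslant\nu_0(F)-\log\psi(e^F)\ .
\end{equation}

\step2 Fix $k$, let $\omega=k/|k|$, and let $a(t)$ be smooth and nonincreasing with $a(0)\leqslant1$ and $a(T)=0$. For small $\epsilon$, let $\nu_t^\epsilon$ be the image of $\mu_t$ under the diffeomorphism
$$x_i\mapsto x_i+\epsilon\,a(t)\frac{\omega}{|k|}\sin(kx_i),\qquad i=1,\dots,N .$$
Write $s_i=\sin(kx_i)$ and $c_i=\cos(kx_i)$. The Jacobian in $x_i$ is $J_i=1+\epsilon ac_i$. By translation invariance, for $F=\sum_ic_i$,
$$\psi(F)=0,\qquad\psi(F^2)=\tfrac N2\Sigma_N(k),\qquad\partial_\epsilon\nu_0^\epsilon(F)|_{\epsilon=0}=-\tfrac N2a(0).$$
Apply \eqref{action} to $-\epsilon a(0)F/\Sigma_N(k)$ and expand to second order in $\epsilon$. This gives
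\begin{equation}\label{Q}
\frac{a(0)^2}{\Sigma_N(k)}\leqslant Q:=\frac2N\,\partial_\epsilon^2\mathcal A[\nu^\epsilon]\big|_{\epsilon=0}\ .
\end{equation}

\step3 We compute the four contributions to $Q$. Let $W_i$ and $G_i$ be the components of $W_t$ and $\nabla\log\mu_t$ along $\omega$ in the $i$th variable. They are invariant under a common translation of the particles. We may therefore replace $s_i^2$ and $c_i^2$ by $\frac12$, and $s_ic_i$ by $0$, in each expectation.

The entropy is $\Ent(\psi)-\sum_i\psi(\log J_i)$, and contributes $\frac12a(0)^2$.

At the image point, $W_i$ is replaced by $W_i+\epsilon(\dot as_i/|k|+ac_iW_i)$, and the transverse components are unchanged. The contribution is $\int(\dot a^2/k^2+a^2N^{-1}\sum_i\mu_t(W_i^2))\,dt$.

Similarly $G_i$ is replaced by $G_i/J_i+\epsilon a|k|s_i/J_i^2$. The coefficient of $\epsilon^2$ in its square is $a^2(k^2s_i^2+3c_i^2G_i^2-6|k|s_ic_iG_i)$. The contribution is $\int a^2(\frac{k^2}4+\frac3{4N}\sum_i\mu_t(G_i^2))\,dt$.

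If $v$ is smooth, the second derivative of $v(x_i-x_j)$ is $a^2k^{-2}(s_i-s_j)^2\partial_\omega^2v(x_i-x_j)$. Its average over translations is $a^2h(x_i-x_j)$, where $h=k^{-2}(1-\cos kx)\partial_\omega^2v$. We have $h(0)=0$ and
$$\hat h(q)=\frac{P(q+k)+P(q-k)-2P(q)}{2k^2},\qquad P(q)=(q\cdot\omega)^2\hat v(q),$$
so that $\hat h(0)=\hat v(k)$. The contribution is therefore
\begin{equation}\label{pot}
\int_0^Ta^2\Big(\rho\hat v(k)+\frac1{N|\Lambda|}\sum_{q\neq0}\hat h(q)\,\mu_t(|n_q|^2)\Big)dt\ .
\end{equation}
This formula holds without smoothness. Indeed $\nu_t^\epsilon$ is $C^2$ in $\epsilon$, so with $\mu_t$ held fixed the second derivative is a continuous linear functional of $v$ in the supremum norm. We may thus insert a smooth cutoff in $\hat v$ and remove it by dominated convergence, using $|\nabla^2P(q)|\leqslant C\lambda\jk q^{-s}$.

\step4 The last bound gives $|\hat h(q)|\leqslant C\lambda\jk q^{-s}$ if $|k|\leqslant1$ or $|q|\geqslant2|k|$. Otherwise $|\hat h(q)|\leqslant C\lambda/k^2$. In all cases $|\hat h(q)|\leqslant C\jk k^{s-2}\hat v(q)$. Since $a^2$ is nonincreasing, the first inequality in \eqref{ap} bounds the second term of \eqref{pot} by $C\jk k^{s-2}\varepsilon_N\int a^2$.

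Next, \eqref{gsr} and $\V\geqslant\V_*$ give $\mu_t(|\nabla\log\mu_t|^2)\leqslant8N\varepsilon_N+4\mu_t(|W_t|^2)$. Hence
$$\sum_i\mu_t(W_i^2+\tfrac34G_i^2)\leqslant6N\varepsilon_N+4\mu_t(|W_t|^2).$$
With $b=\frac{k^2}4+\rho\hat v(k)+C\jk k^{s-2}\varepsilon_N$, the second inequality in \eqref{ap} now yields
$$Q\leqslant\frac{a(0)^2}2+\int_0^T\Big(\frac{\dot a^2}{k^2}+ba^2\Big)dt+8\varepsilon_N+C\frac{\log(2+\rho)}\rho\ .$$
Take $a=e^{-\gamma t}-e^{-\gamma T}$ with $\gamma=|k|\sqrt b$, and let $T\to\infty$. The integral tends to $\sqrt b/|k|$, and \eqref{Q} becomes \eqref{cr}. \qed

\section{Existence of solutions -- Proof of Theorem~\ref{exist}}

\step1 Here $L^1$ norms and the convolution $\star$ refer to $dk/(2\pi)^3$. For $U=\rho\hat u$, define
\begin{gather*}
Z=\hat v\star U,\qquad\zeta=\rho\hat v-Z,\qquad A=\rho^{-1}U\star(U\zeta),\\
\Gamma=\rho^{-2}\int\frac{dq}{(2\pi)^3}\,\zeta(q)\,\big(U(\cdot+q)U\big)\star\big(U(\cdot-q)U\big),\\
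B_0=\rho^{-1}U\star(U^2\zeta),\qquad B_1=2\rho^{-1}U\star(UA),\qquad B_2=\tfrac12(\Gamma-\rho^{-1}U\star\Gamma).
\end{gather*}
Then $\zeta=\rho\hat S$, $A=\rho^2\widehat{uK}$ and $\Gamma=\rho^3\hat L_4$. With $\Sigma=1-U$, the Fourier transform of \eqref{full} is
\begin{equation}\label{quad}
\zeta\Sigma^2+(k^2+2A)\Sigma-(k^2+B)=0,
\end{equation}
where $B=B_0-B_1-B_2$. The big equation has $B=B_0-B_1$, and the medium equation has $A=B=0$. We define a map $\Phi$ by
\begin{equation}\label{root}
1-\Phi(U)=\frac{2(k^2+B)}{k^2+2A+\sqrt{\mathcal D}},\qquad\mathcal D=(k^2+2A)^2+4\zeta(k^2+B).
\end{equation}
As a function of the numbers $Z,A,B$, this root $\Sigma$ of \eqref{quad} satisfies
\begin{equation}\label{diff}
\sqrt{\mathcal D}\,d\Sigma=\Sigma^2dZ-2\Sigma\,dA+dB\ .
\end{equation}

We work with real, radial, continuous functions and the norm $\|F\|_*=\|F\|_\infty+k_*^{-3}\|F\|_1$. Since $0\leqslant U_\B\leqslant\min\{1,\rho\hat v/k^2\}$, we have $\|U_\B\|_*\leqslant C$. Consider the ball $\|U-U_\B\|_*\leqslant r$, with $r\leqslant1$ to be chosen. We use $\|F\star G\|_*\leqslant\|F\|_1\|G\|_*$, $\|FG\|_*\leqslant\|F\|_\infty\|G\|_*$ and \eqref{kstar}. They give $\|\zeta\|_1\leqslant C\sigma$ and
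\begin{equation}\label{sizes}
\|Z\|_*+\|A\|_*+\|B_0\|_*\leqslant C\lambda,\qquad\|B_1\|_*+\|B_2\|_*+\|B_0-U\star(U^2\hat v)\|_*\leqslant C\lambda\rho^{-1/2}.
\end{equation}
All these maps are polynomial in $U$, and the same estimates show that $Z,A,B$ are Lipschitz on the ball with constant $C\lambda$.

\step2 Consider the full or the big equation. Choose a constant $M$ so large that $|Z|,|A|,|B|\leqslant k^2/100$ when $k^2\geqslant M\lambda$. In that region $0<\Sigma\leqslant C$ and $\mathcal D\geqslant ck^2(k^2+\rho\hat v)$. The right side is at least $c\sigma\lambda$ for $|k|\leqslant1$, and at least $ck_*^4$ for $|k|\geqslant1$.

Now let $k^2\leqslant M\lambda$. Since $\sigma\geqslant1$, $U_\B$ is bounded below on each fixed ball, so $U_\B\star(U_\B^2\hat v)\geqslant c\lambda$. By \eqref{sizes}, $B\geqslant c\lambda$ if we first take $r$ small and then $\rho_0$ large. Moreover $\zeta$ is comparable to $\sigma=\rho\lambda$. Thus $\mathcal D\geqslant c\sigma\lambda$, the denominator in \eqref{root} is at least $\frac12\sqrt{\mathcal D}$, and both $\Sigma$ and $\Sigma_\B$ lie in $[0,C\rho^{-1/2}]$.

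In both regions $\lambda/\sqrt{\mathcal D}\leqslant C\max\{\rho^{-1/2},\lambda/k_*^2\}\leqslant C\eta^2$. By \eqref{diff}, $\Phi$ is Lipschitz on the ball with constant $C\eta^2$. In the first region we may also integrate \eqref{diff} along the segment from $(Z,A,B)$ to $0$, where the root is $\Sigma_\B$. Combining this with the bound in the second region, which is a bounded set, we find $\|\Phi(U)-U_\B\|_*\leqslant C\eta^2$. For large $\rho_0$, $\Phi$ is therefore a contraction of the ball.

\step3 For the medium equation the root is $\Sigma=2/(1+\sqrt{1+4\zeta/k^2})$, and $k^2+4\zeta\geqslant ck_*^2$ by \eqref{kstar}. Since $\Sigma\leqslant2|k|(k^2+4\zeta)^{-1/2}$, \eqref{diff} gives $|d\Sigma|\leqslant Ck_*^{-2}\Sigma\,|dZ|$. So $\Phi$ is again a contraction of the ball, and $|\Sigma/\Sigma_\B-1|\leqslant C\eta^2$.

In each case the fixed point is in $L^1\cap L^\infty$. Hence $u$ is continuous and square integrable, and $\|u\|_\infty\leqslant Ck_*^3/\rho<1$. All integrals in \eqref{full} converge absolutely, and the equation holds in the sense of distributions. \qed

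\section{High density and weak coupling -- Proof of Theorems~\ref{high} and \ref{weak}}

\step1 We first show that, under the hypotheses of Lemma~\ref{urn},
\begin{equation}\label{main}
\dd(U_\B)\leqslant C\Big(\frac\lambda{k_*}+\frac{\log\rho}\rho+\delta\min\{1,\sigma\}\Big)\|\Sigma_\B\|\ .
\end{equation}
We have $\hat w\Sigma_\B\leqslant\min\{\hat w,|k|\sqrt{\hat w/\sigma}\}$. Splitting the integrals at $|k|=k_*$ and using $s\geqslant4$ and \eqref{kstar}, we get
\begin{equation}\label{ints}
\|\Sigma_\B\|\leqslant\frac C{k_*},\qquad\int\frac{dk}{\jk k^2(k^2+\rho\hat v)}\leqslant\frac C{k_*}\ .
\end{equation}
By Lemma~\ref{urn}, $\lim\varepsilon_N\leqslant\lambda\|\Sigma_\B\|\leqslant C\lambda/k_*$. By Theorem~\ref{lower} and the concavity of the square root,
$$(\Sigma_\B-\Sigma_N)_+\leqslant\Sigma_\B\Big(\frac{\Sigma_\B}{\Sigma_N}-1\Big)_+\leqslant\frac{C\jk k^{s-2}\varepsilon_N}{k^2+\rho\hat v}+C\Big(\varepsilon_N+\frac{\log\rho}\rho\Big)\Sigma_\B\ .$$
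Together with \eqref{ints}, this gives
$$\limsup_{N\to\infty}\|(\Sigma_\B-\Sigma_N)_+\|_N\leqslant C\Big(\frac\lambda{k_*}+\frac{\log\rho}\rho\Big)\|\Sigma_\B\|\ .$$
The identity \eqref{sum2} supplies the other side:
$$\|\Sigma_N-\Sigma_\B\|_N=2\|(\Sigma_\B-\Sigma_N)_+\|_N+\frac2\lambda\varepsilon_N-\|\Sigma_\B\|_N\ .$$
Now \eqref{main} follows from Lemma~\ref{urn}.

\step2 If $\sigma\geqslant1$, the bracket in \eqref{main} is at most $C\eta$, and $\|U_\B\|\geqslant c$. Since $\dd(F)\leqslant\dd(U_\B)+\|F-U_\B\|$ for bounded continuous $F$, Theorem~\ref{exist} gives \eqref{high1} and \eqref{high2}. Also $|\lim\varepsilon_N-\varepsilon_\B|\leqslant\frac\lambda2\dd(U_\B)$, which is \eqref{high3}. This proves Theorem~\ref{high}.

\step3 If $\rho^{-1/2}\leqslant\sigma\leqslant1$, then \eqref{main} gives $\dd(U_\B)\leqslant C\sigma^{3/2}\rho^{-3/20}$. Let $u$ solve \eqref{simple}, and let $U=\rho\hat u$. Then $|U|\leqslant1$ and
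\begin{equation}\label{sf}
(k^2+4e)U=\rho\hat S+2eU^2,\qquad|\rho\hat S|\leqslant2e\leqslant C\sigma,\qquad|\rho\hat S-\rho\hat v|\leqslant\rho\int uv\leqslant C\lambda\ .
\end{equation}
Hence $|U|\leqslant C\sigma/k^2$ and $|2e-\rho\hat v(k)|\leqslant C(\lambda+\sigma k^2)$. We rewrite the equation as
$$k^2U-\rho\hat v(1-U)^2=(\rho\hat S-\rho\hat v)+(2e-\rho\hat v)(U^2-2U)\ .$$
The right side is $O(\lambda+\sigma^2)$. The left side vanishes at $U_\B$, and its derivative in $U$ is at least $k^2$ for $U\leqslant1$. Therefore $|U-U_\B|\leqslant C(\lambda+\sigma^2)/k^2$ and $\|U-U_\B\|\leqslant C(\lambda+\sigma^2)$. Since $\lambda\leqslant\sigma^{3/2}\rho^{-1/4}$, Theorem~\ref{weak} follows. \qed

\begin{remark}
Fix $\lambda$ and let $\rho\to\infty$. By \eqref{sf}, the simple equation gives $\rho\hat u\to1-\sqrt{1-\hat v/\hat v(0)}$, whereas the true limit is $1$. So it does not satisfy \eqref{high1}, although its energy is correct to leading order. For the full and big equations, \eqref{sizes} shows that $B\to v(0)$, and \eqref{root} gives $\sqrt\rho\,\Sigma\to\sqrt{(k^2+v(0))/\hat v}$. When $s>8$, \eqref{high2} identifies the true limit as $|k|/\sqrt{\hat v}$. At this order, only the medium equation is correct.
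\end{remark}

\section{Low density -- Proof of Theorem~\ref{low}}

We may assume $v\not\equiv0$. Let $G_t$ be the kernel of $e^{t\Delta}$ on $\R^3$. As $t\to\infty$, $\pi_t=e^{t(\Delta-v)}1$ decreases to the zero energy scattering solution $f>0$, and $\int vf=4\pi a$, where $a$ is the scattering length. We show that both $1-u_N$ and $1-u$ approach $f$ in $L^1(v\,dx)$.

Fix a small $\epsilon>0$, and define $T$ by $\rho T^{3/2}=\epsilon^{-1/2}$. Limits are taken in the order $N\to\infty$, $\rho\to0$, $\epsilon\to0$. We use the measure \eqref{path} and the bound $E\leqslant C\rho N$. For two paths, put $I(\omega,\omega')=\int_0^Tv(\omega(t)-\omega'(t))\,dt$. Let $\mathsf E_i$ denote the expectation over a new Brownian path started at $y_i$.

\step1 {\em Few starting points are close together.} Choose, as a measurable function of $Y$, a maximal family $\mathcal M$ of disjoint pairs with $|y_i-y_j|\leqslant\epsilon\sqrt T$. Let $p_{ij}=\mathsf E_i\mathsf E_je^{-I}$. Discarding all other interactions in \eqref{path} gives $\EE\prod_{\mathcal M}p_{ij}^{-1}\leqslant e^{TE}$. By Jensen's inequality, $\EE\sum_{\mathcal M}(1-p_{ij})\leqslant TE$. By Duhamel's formula, for $|x|\leqslant\epsilon\sqrt T$ and $\epsilon^2T\geqslant1$,
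$$1-\pi_T(x)=\int_0^TG_t*(v\pi_{T-t})(x)\,dt\geqslant\int_{\epsilon^2T/2}^{\epsilon^2T}G_t*(vf)(x)\,dt\geqslant\frac c{\epsilon\sqrt T}\ .$$
Periodization only increases $v$, so this also bounds $1-p_{ij}$ from below. Hence $\EE|\mathcal M|\leqslant C\epsilon^{1/2}N$. Let $\mathcal G$ be the set of unpaired indices. Their starting points are $\epsilon\sqrt T$-separated.

\step2 {\em A new path rarely meets the others.} Put $I_i(\omega)=\sum_{l\neq i}I(\omega,B_l)$ and $z_i=\mathsf E_ie^{-I_i}$. For a set of indices $A\ni i$, define $z_i^A$ in the same way, summing only over $l\notin A$. Keep only the interactions between $A$ and its complement in \eqref{path}, and integrate over the paths in $A$ first. This gives $\EE\prod_{i\in A}(z_i^A)^{-1}\leqslant e^{TE}$, so $\EE\sum_{i\in A}(1-z_i^A)\leqslant TE$. With $A'=A^c\cup\{i\}$ we have $1-z_i\leqslant(1-z_i^A)+(1-z_i^{A'})$. Averaging over all sets $A$, we obtain
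\begin{equation}\label{surv}
\EE\sum_i(1-z_i)\leqslant4TE\ .
\end{equation}

\step3 {\em Resampling a pair.} Let $\phi$ be even and supported in a fixed ball, with $0\leqslant\phi\leqslant v$, and let $F_t=e^{t(\Delta-v)}\phi$. Condition on $Y$ and on all paths except $B_i$ and $B_j$. The conditional law of these two is Wiener measure times their Boltzmann weight, divided by a constant that is at most $1$. The weight at $(\omega,\omega')$ is at least
$$e^{-I(\omega,\omega')}-(1-e^{-I_i(\omega)})-(1-e^{-I_j(\omega')}).$$
By separation, $\sum_{j\in\mathcal G}\mathsf E_j\phi(x-\omega'(T))\leqslant C\epsilon^{-3}T^{-3/2}$ for all $x$. Summing over $i\neq j$ in $\mathcal G$ and using \eqref{surv}, we find
\begin{equation}\label{pair}
\frac{N(N-1)}{|\Lambda|}\int\phi(1-u_N)\geqslant\EE\sum_{i\neq j\in\mathcal G}F_T(y_i-y_j)-C\epsilon^{-3}T^{-1/2}\rho N\ .
\end{equation}
Here $F_T$ is computed on the torus. As $N\to\infty$ it converges to its counterpart on $\R^3$, locally uniformly and uniformly in $\phi$.

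\step4 On $\R^3$ we have
$$F_T=G_T*\phi-\int_0^TG_{T-t}*(vF_t)\,dt,\qquad0\leqslant F_t\leqslant C\jk t^{-3/2},\qquad\int\phi-\int_0^\infty\!\!\int vF_t\,dx\,dt=\int\phi f .$$
The times $t\geqslant T/2$ contribute at most $CT^{-3/2}|x|^{-1}$ to $F_T(x)$. Applying dominated convergence to the remaining times, we get, as $T\to\infty$,
\begin{equation}\label{llt}
F_T(x)=\Big(\int\phi f+o(1)\Big)G_T(x)\qquad\text{for }\epsilon\sqrt T\leqslant|x|\leqslant\sqrt T/\epsilon,
\end{equation}
uniformly in $x$ and $\phi$. The periodized $G_T$ is of positive type, so
$$\EE\sum_{i,j\in\mathcal G}G_T(y_i-y_j)\geqslant\frac{\EE|\mathcal G|^2}{|\Lambda|}\geqslant(1-C\epsilon^{1/2})\rho N\ .$$
The diagonal contributes at most $CNT^{-3/2}=C\epsilon^{1/2}\rho N$ to this sum. By separation, the pairs at distance greater than $\sqrt T/\epsilon$ contribute at most $C\epsilon^{-3}e^{-c/\epsilon^2}NT^{-3/2}\leqslant C\epsilon^{1/2}\rho N$. Since $F_T\geqslant0$, \eqref{pair} and \eqref{llt} give
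$$\int\phi(1-u_N)\geqslant\int\phi f-C\epsilon^{1/2}-o(1),$$
uniformly in $\phi$.

\step5 Take $\phi=v$ on the part of the ball where $1-u_N<f$, and $\phi=0$ elsewhere. Letting $\epsilon\to0$ and then enlarging the ball, we find that $\int v(f-1+u_N)_+\to0$. Dyson's upper bound \cite{Dy57}, \cite[Theorem~2.2]{LSSY05} states that $\lim E/N\leqslant2\pi a\rho(1+o(1))$. By \eqref{sum}, $\int v(1-u_N)\leqslant\int vf+o(1)$. Hence $\int v|1-u_N-f|\to0$.

For the simple equation, $u\geqslant(-\Delta+v+4e)^{-1}v$, and the right side increases to $1-f$ as $e\to0$. Also $\int v(1-u)=2e/\rho\to4\pi a$ by \cite[Theorem~1.4]{CJL20}. Hence $\int v|1-u-f|\to0$. \qed

\section{Bounds on $\mu_t$ -- Proof of Lemma~\ref{apriori}}

By \eqref{path}, $\EE\exp\int_0^T\V(B(t))\,dt=e^{TE}$. Jensen's inequality gives the first bound.

For the second, the equality case of \eqref{Ddot} reads $\frac d{dt}D(\mu_t)=-\mu_t(|W_t|^2)$. Therefore
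$$\int_0^\infty\mu_t(|W_t|^2)\,dt\leqslant D(\psi)=\log\|\psi\|_2-\tfrac12\Ent(\psi)\leqslant-\log\int\Psi\leqslant\tfrac12\Ent(\Psi^2),$$
the last step by Jensen's inequality. It remains to show that
\begin{equation}\label{ent}
\Ent(\Psi^2)\leqslant4N\varepsilon_N+CN\frac{\log(2+\rho)}\rho\ .
\end{equation}
Let $X$ have density $\Psi^2$. Let $X'$ be obtained by adding an independent standard Gaussian to each coordinate, and call its density $\nu$. Along the heat flow $e^{t\Delta/2}$, the entropy decreases at a rate equal to half the Fisher information, which is nonincreasing. Initially the Fisher information is $4\int|\nabla\Psi|^2\leqslant8N\varepsilon_N$. So $\Ent(\Psi^2)\leqslant\Ent(\nu)+4N\varepsilon_N$.

We bound $\Ent(\nu)$ by the chain rule, in the spirit of entropic proofs of de Finetti's theorem such as \cite{GK21}. Let $m=N-i+1$, and let $\theta_i$ be the empirical measure of $X_i,\dots,X_N$, smoothed by the Gaussian. By exchangeability, the law of $X_i'$ given $X_1',\dots,X_{i-1}'$ is a conditional expectation of $\theta_i$. By convexity,
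$$\Ent(\nu)\leqslant\sum_i\EE\Ent(\theta_i)\leqslant\sum_i\log\EE\int\theta_i^2\ .$$
With $\mathcal S(k)=N^{-1}\Psi^2(|n_k|^2)$, exchangeability also gives
$$\EE\int\theta_i^2\leqslant1+\sum_{k\neq0}e^{-k^2}\Big(\frac1m+\frac{\mathcal S(k)}{N-1}\Big)\leqslant1+\frac{C|\Lambda|}m\ .$$
Here we used $e^{-k^2}\leqslant C\hat w(k)$ and $\frac\lambda2\|\mathcal S\|_N\leqslant\varepsilon_N\leqslant C\lambda$. Thus $\Ent(\nu)\leqslant N\int_0^1\log(1+\frac C{\rho t})\,dt$, and \eqref{ent} follows. \qed

\section{A trial state from an urn -- Proof of Lemma~\ref{urn}}

\step1 {\em Reduction to a torus of polynomial size.} As in \cite{YY09}, we patch together periodic states. Let $\Lambda'$ be a torus of side $\ell$, with $M=\rho\ell^3$ an integer. Let $\nu$ be a positive, Lipschitz, translation invariant density of $M$ particles on $\Lambda'$. We claim that
\begin{equation}\label{patch}
\lim_{N\to\infty}\frac EN\leqslant\frac{\mathcal E(\nu)}M+\frac{C\rho}\ell\ .
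\end{equation}
Choose a smooth $q$, supported in $[-1,\ell+1]^3$ and equal to $1$ on $[1,\ell-1]^3$, with $|\nabla q|\leqslant C$ and $\sum_{z\in\ell\mathbb Z^3}q(x+z)^2=1$. Then $\ell^{-3M}\nu\prod_iq(x_i)^2$ is a probability density on $\R^{3M}$. Place independent translates of it at the points of $\ell\mathbb Z^3$, in a large torus whose side is a multiple of $\ell$.

The kinetic energy of one copy exceeds that of $\nu$ by $\frac12\rho\int|\nabla q|^2\leqslant CM/\ell$, since the cross term vanishes after summing over $z$. Its internal interaction is at most $\nu(\V)$, because $v\geqslant0$. Its interaction with the other copies is at most $\rho^2\iint v(x-y)q(x)^2(1-q(y)^2)\leqslant C\rho M/\ell$. Now \eqref{gsr} gives \eqref{patch}.

We take $\rho^p\leqslant\ell\leqslant2\rho^p$, where $p$ is a large constant.

\step2 {\em The state.} For $k\ne0$ in the dual lattice of $\Lambda'$ and $1\leqslant j\leqslant M$, define
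$$\kappa(k)=\sqrt{1+4\rho\hat v(k)/k^2}-1,\qquad P(k)=M\Big(1+\frac1{\kappa(k)}\Big),\qquad c_j(k)=\frac1{P(k)-j+1}\ .$$
Let $C_j(x)=\sum_{k\neq0}c_j(k)e^{ikx}$ and $n_k^{(j)}=\sum_{i\leqslant j}e^{-ikx_i}$, and put
$$f_j(x)=\sum_{i<j}C_j(x-x_i)=\sum_{k\neq0}c_j(k)\,n_k^{(j-1)}e^{ikx}\ .$$
Given $x_1,\dots,x_{j-1}$, we draw $x_j$ from the density
$$p_j(x)=1-\vartheta\big(\|f_j\|_\infty/\delta\big)f_j(x),\qquad\vartheta(t)=\min\{1,(2-t)_+\}\ .$$
Since $f_j$ has mean zero and $|p_j-1|\leqslant2\delta$, the product $\nu=\prod_jp_j(x_j)$ is a density as in Step 1. Write $\EE_j$ for the expectation given $x_1,\dots,x_{j-1}$.

\step3 {\em The cutoff is almost never active.} Put $\beta=M^{-1}\sum_k\kappa(k)$. Then $|C_j|\leqslant\beta$ and $\sum_j\sum_kc_j(k)^2\leqslant\beta$. From $\kappa\leqslant2\min\{\sqrt{\rho\hat v}/|k|,\rho\hat v/k^2\}$ we get $\beta\leqslant C\rho^{-1/2}\log\rho$ if $\sigma>1$, and $\beta\leqslant C/\rho$ if $\sigma\leqslant1$. In both cases $\delta^2/\beta\geqslant\rho^{1/11}$ for large $\rho$.

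If $\|f_j\|_\infty<\delta$, then $\EE_je^{-ikx_j}=-c_jn_k^{(j-1)}$. Since $c_{j+1}(1-c_j)=c_j$, it follows that
$$f_{j+1}(x)-f_j(x)=C_{j+1}(x-x_j)-\EE_jC_{j+1}(x-x_j)\ .$$
This is the analogue of the martingale for sampling without replacement \cite{Se74}. Stop at the first $j$ with $\|f_j\|_\infty\geqslant\delta$. For each $x$, the stopped sequence $f_j(x)$ is a martingale starting at $0$. Its increments are at most $2\beta$, and its conditional variances sum to at most $2\beta$. Freedman's inequality \cite{Fr75} bounds the probability that its modulus reaches $\delta/2$ by
$$2\exp\Big(-\frac{(\delta/2)^2}{4\beta+2\beta\delta/3}\Big)\leqslant2e^{-c\rho^{1/11}}.$$
The Lipschitz constant of $f_j$ is at most $\sum_k|k|\kappa(k)$, which is bounded by a power of $\rho$. A union bound over a net of polynomial size shows that $\max_j\|f_j\|_\infty<\delta$ except on an event of probability $O(\rho^{-\infty})$, that is, smaller than every power of $\rho$. The quantities $M$, $\|\V\|_\infty$ and $\|\nabla\log p_j\|_\infty$ are bounded by powers of $\rho$. So this event contributes $O(\rho^{-\infty})$ to each expectation below.

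\step4 {\em The energy.} The numbers $m_j=\EE|n_k^{(j)}|^2$ satisfy $m_j=(1-2c_j)m_{j-1}+1+O(\rho^{-\infty})$, with $m_0=0$ and $|1-2c_j|\leqslant1$. Hence, uniformly in $k$,
\begin{equation}\label{hyper}
m_j=\frac{j(P-j)}{P-1}+O(\rho^{-\infty}),\qquad\frac{m_M}M=\frac P{P-1}\frac1{1+\kappa}+O(\rho^{-\infty})\ .
\end{equation}
Next, $\nabla_{x_i}\log\nu=\sum_{j\geqslant i}\nabla_{x_i}\log p_j(x_j)$. For $j>i$ the summand has $\EE_j$-mean zero, because $p_j$ is normalized. The summands are therefore orthogonal, and by Parseval's identity
$$\nu(|\nabla\log\nu|^2)\leqslant\frac1{1-\delta}\sum_{k\neq0}k^2\sum_{j=1}^Mc_j^2\,(m_{j-1}+j-1)+O(\rho^{-\infty})\ .$$
With the leading term of \eqref{hyper} inserted, the inner sum is
$$\frac1{P-1}\sum_{t=0}^{M-1}\frac{t(2P-t-1)}{(P-t)^2}\leqslant\frac1{P-1}\int_0^M\Big(\frac{P^2}{(P-t)^2}-1\Big)dt=\frac P{P-1}\frac{\kappa^2}{1+\kappa}\ .$$
Since $P\geqslant M$, with $\V_*$ now referring to $\Lambda'$,
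\begin{equation}\label{trial}
\frac{\mathcal E(\nu)-\V_*}M\leqslant\frac1{M-1}\sum_{k\neq0}\Big(\frac{k^2\kappa^2}{8(1-\delta)(1+\kappa)}+\frac{\rho\hat v}{2(1+\kappa)}\Big)+O(\rho^{-\infty})\ .
\end{equation}

Because $4\rho\hat v=k^2(\kappa^2+2\kappa)$, the summand at $\delta=0$ equals $\frac14k^2\kappa=\frac12\rho\hat v\Sigma_\B$. The gradient of this function is at most $\rho^C\jk k^{-s}$, with $C$ independent of $p$. For large $p$, replacing sums by integrals, here and in $\V_*$, therefore costs $O(\rho^{-10})$, and so does the last term of \eqref{patch}. At $\delta=0$ the right side of \eqref{trial} is thus $\varepsilon_\B+O(\rho^{-10})$.

Finally, the sum of the kinetic terms in \eqref{trial} is at most $C\varepsilon_\B$. By $\kappa\leqslant2\rho\hat v/k^2$ it is also at most $C\lambda\sigma$. Since $\varepsilon_\B\geqslant c\lambda\min\{1,\sigma^{-1/2}\}$, the factor $(1-\delta)^{-1}$ costs at most $C\delta\min\{1,\sigma\}\varepsilon_\B$, and this also absorbs $O(\rho^{-10})$. \qed

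\end{document}
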